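\documentclass[12pt,titlepage]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\kT}{k_{\rm B}T}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{titlepage}
\parindent 0pt
{\Large\bf
Re-entrant phase transition of the antiferromagnetic Ising model
on all hypercubic lattices of dimension four or more:
rigorous study of the hard-sphere lattice gas
}

\bigskip

\begin{description}
\item[Running title]
Re-entrant phase transition from four dimensions on

\item[Keywords]
Antiferromagnetic Ising model, Hard-sphere lattice gas,
Reflection positivity, Entropy

\item[PACS classification codes]
05.50.+q, 64.60.Cn, 75.10.Hk
\end{description}

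\bigskip

{\bf Abstract}

We prove that the lattice gas with nearest neighbour exclusion is ordered
at every activity $z\ge 2.2$ on the simple cubic lattice,
and at every $z\ge 0.88$ on the hypercubic lattice $\Z^d$ with $d\ge4$.
The proof extends to the antiferromagnetic Ising model
in a magnetic field.
It shows that this model has a re-entrant phase transition
on $\Z^d$ for every $d\ge4$,
in an explicit range of fields and temperatures.
Re-entrance had been proved only in sufficiently high dimensions.
It is known not to occur for $d=2$, and simulations exclude it for $d=3$.
\end{titlepage}

\section{Introduction}
A magnetic field that destroys the order of an antiferromagnet
at zero temperature need not destroy it at all temperatures.
We study this effect for the Hamiltonian
\[
{\cal H}=|J|\sum_{\langle xy\rangle}s_x\,s_y-H\sum_x s_x
\]
on the hypercubic lattice $\Z^d$.
Here $s_x=\pm1$, $\langle xy\rangle$ runs over the nearest neighbour bonds,
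$J<0$ is the coupling, and $H\ge0$ is the field.
We call the system {\em paramagnetic\/} if it has a single Gibbs state
and {\em ordered\/} otherwise.
Parts of the phase diagram have been established by
the contour method \cite{Dobrushin68b},
uniqueness criteria \cite{Dobrushin68a,DKS85},
contours combined with entropy estimates \cite{PeledSpinka20},
and chessboard estimates with coarse graining \cite{JiangLang26}.

Let $q=2d$ be the coordination number.
Above the critical field $H_{\rm c}=q|J|$
the only ground state has all spins up.
The transition is {\em re-entrant\/} if, for $H$ slightly above $H_{\rm c}$,
the system is paramagnetic at low and at high temperature
but ordered in between.

On the square lattice Dobrushin, Kolafa and Shlosman
proved that this does not happen \cite{DKS85}.
Yamagata reached the same conclusion for the simple cubic lattice
by a Monte Carlo study \cite{Yamagata95}.
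Numerical work predicts re-entrance
on the body-centred cubic lattice \cite{Landau77,Racz80}.
Peled and Spinka proved that it occurs on $\Z^d$
when $d$ is sufficiently large \cite{PeledSpinka20}.
To our knowledge it has not been proved in any specified dimension.
Our aim is to prove it for every $d\ge4$.
According to the results for $d=2$ and $3$,
this is the whole range of dimensions in which it can be expected.

Section~\ref{sec:gas} rewrites the model as a lattice gas
and recalls the known bounds on its critical activity.
Section~\ref{sec:rp} prepares an inequality for correlation functions.
In section~\ref{sec:res} we combine it with an entropy estimate
and obtain the theorems.
Section~\ref{sec:sum} summarizes them and says what remains open.

\section{Hard-sphere lattice gas}
\label{sec:gas}
We regard a down spin as an atom and put $n_x=(1-s_x)/2$.
Up to a constant factor, the weight of a configuration
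with $N$ atoms and $P$ neighbouring pairs of atoms is $z^Nb^P$, where
\begin{equation}
z=\exp\left[-\frac{2(H-H_{\rm c})}{\kT}\right],
\qquad
b=\exp\left[-\frac{4|J|}{\kT}\right].
\label{eqn:zb}
\end{equation}
We allow all $z>0$ and $0\le b\le1$, with $0^0=1$.
The case $b=0$ is the hard-sphere lattice gas, or hard-core model.
It is the limit $T\to0$ along the line $H=H_{\rm c}+a\kT$, with $z=e^{-2a}$.
One therefore expects re-entrance precisely when its critical activity
$z_{\rm c}$ is less than one \cite{Racz80}.

For the simple cubic lattice, series expansions gave
$z_{\rm c}=1.09(7)$ \cite{Gaunt67},
Yamagata found $1.0588(3)$ \cite{Yamagata95},
and later simulations give about $1.056$ \cite{HeringaBlote96}.
The cases $d=4,5,6$ were simulated in \cite{HBL00}.
Uniqueness of the Gibbs state is proved for
$z<2.538$, $0.822$, $0.508$, $0.367$ and $0.288$
in $d=2,3,4,5$ and $6$, respectively \cite{SSSY17}.
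Order is proved for $z>5.3506$ in $d=2$ \cite{Blanca19}.
In high dimensions the threshold for order was lowered by
Galvin and Kahn \cite{GalvinKahn04},
Peled and Samotij \cite{PeledSamotij14},
Hadas and Peled \cite{HadasPeled26},
and Keevash \cite{Keevash26},
who obtained the asymptotic value $e/2d$.
These four results contain unspecified constants or require $d$ to be large.
They do not decide whether order occurs below $z=1$ in a dimension
such as $4$ or $5$.

We shall use the following standard facts \cite{GHM01,Georgii11,Ruelle04}.
Let A and B be the even and the odd sublattice.
Put $\sigma_x=n_x$ on A and $\sigma_x=1-n_x$ on B,
and multiply the weight by $\exp(h\sum_x\sigma_x)$,
where $h$ is an auxiliary staggered field.
\begin{enumerate}
\item
In the variables $\sigma_x$ the finite-volume states satisfy
the FKG inequality, also after some of the variables have been fixed.

\item
The states with boundary condition $\sigma\equiv1$ converge
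to a Gibbs state $\mu_h$ along any sequence of boxes increasing to $\Z^d$.
It is invariant under the lattice symmetries that preserve A,
and $\mu_h(\sigma_x)$ is non-decreasing in $h$.
At $h=0$ there are several Gibbs states if and only if
A and B have different densities in $\mu_0$.
Thus order means antiferromagnetic order.

\item
If the Gibbs state $\mu$ at $h=0$ is unique,
it has all the lattice symmetries and satisfies the variational principle
\begin{equation}
p={\rm Ent}(\mu)+\rho\ln z+d\,\mu(n_0n_{e_1})\ln b .
\label{eqn:var}
\end{equation}
Here $p$ is the limit of the logarithm of the partition function per site,
$\rho=\mu(n_0)>0$ is the density, $e_i$ are the unit vectors,
and $0\ln0=0$.
The entropy per site, ${\rm Ent}(\mu)$, is the conditional entropy of $n_0$
given the sites that precede $0$ in lexicographic order.
\end{enumerate}
By keeping only the configurations in which B is empty we also have
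\begin{equation}
p\ge\tfrac12\ln(1+z).
\label{eqn:low}
\end{equation}

\section{Reflection positivity}
\label{sec:rp}
Let $d\ge3$.
We use the two mirrors $\ell(x)=0$ with $\ell(x)=x_1$ and $\ell(x)=x_1+x_2$,
and write $\theta$ for the reflection in the mirror.
Call $G:\Z^d\to\R$ {\em admissible\/} if it is absolutely summable,
positive definite,
invariant under permutations and sign changes of the coordinates,
and satisfies, for both mirrors,
\begin{equation}
\sum_{x,y}\alpha_x\,\overline{\alpha_y}\;G(x-\theta y)\ge0
\label{eqn:rp}
\end{equation}
whenever $\alpha$ has finite support in $\{\ell\ge0\}$.
Its structure factor,
\[
S(k)=\sum_xG(x)\,e^{ik\cdot x},
\]
is a continuous, non-negative, symmetric function of
the variables $c_i=\cos k_i$.

We shall bound $G(e_1)/G(0)$.
The use of an infrared bound together with a sum rule goes back to
Fr\"ohlich, Simon and Spencer \cite{FSS76}.
Spectral representations along axes and diagonals,
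and monotonicity properties of $S$ that follow from them,
appear in Aizenman and Duminil-Copin \cite{ADC21}.
Qiu has recently used both kinds of mirror to study
rotational invariance \cite{Qiu26a},
and has given an infrared bound for the Ising ferromagnet
whose coefficient involves the nearest neighbour correlation \cite{Qiu26b}.
We prove in full the form that we need.
The first lemma is standard.

\begin{lemma}
\label{lem:spec}
Let $G$ be admissible.
For either mirror write $k=\kappa+\phi\,\nabla\ell$,
with $\kappa$ parallel to the mirror.
There is a finite positive measure $\nu_\kappa$ on $(-1,1)$ such that
\begin{equation}
S(k)=\int\frac{\nu_\kappa(d\omega)}{1-\omega\cos\phi}.
\label{eqn:spec}
\end{equation}
\end{lemma}

\begin{proof}
We have $S=\sum_jg_je^{ij\phi}$ with
$g_j=\sum_{\ell(x)=j}G(x)e^{i\kappa\cdot x}$.
By symmetry $g_j$ is real and even in $j$.
In (\ref{eqn:rp}) take $\alpha_x=\beta_{\ell(x)}e^{i\kappa\cdot x}$,
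restricted to the sites whose projection on the mirror lies in a large cube.
Divide by the volume of the cube and let the cube grow.
Since $G$ is summable, we get
$\sum_{i,j\ge0}\beta_i\overline{\beta_j}\,g_{i+j}\ge0$
for every finite sequence $\beta$.

By Hamburger's theorem, $g_j=\int\tau^{|j|}M(d\tau)$
for a positive measure $M$ on $\R$.
As $\sum_jg_{2j}$ is finite, $M$ is carried by $(-1,1)$
and $\int(1-\tau^2)^{-1}M(d\tau)<\infty$.
We may thus sum under the integral:
\[
S=\int\frac{1-\tau^2}{1+\tau^2-2\tau\cos\phi}\,M(d\tau).
\]
This is (\ref{eqn:spec}) with $\omega=2\tau/(1+\tau^2)$.
\end{proof}

By (\ref{eqn:spec}), a zero of $S$ spreads along every coordinate line.
So $S>0$ everywhere unless $G=0$,
and we exclude that trivial case in the proofs below.
Moreover (\ref{eqn:spec}) and the Cauchy--Schwarz inequality give
$S\,\partial_{c_i}^2S\ge2(\partial_{c_i}S)^2$ for $|c_i|<1$.
Hence
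\begin{equation}
1/S\ \mbox{is concave in each}\ c_i .
\label{eqn:conc}
\end{equation}
The diagonal mirror lets us compare different coordinates.

\begin{lemma}
\label{lem:schur}
Let $G$ be admissible.
When $c_1+c_2$ and $c_3,\ldots,c_d$ are fixed,
$S$ is a non-increasing function of $|c_1-c_2|$.
\end{lemma}

\begin{proof}
Fix $k_3,\ldots,k_d$ and write $k_1=\phi+\psi$, $k_2=\phi-\psi$.
Then $S$ is even and $2\pi$-periodic in each of $\phi$ and $\psi$,
so it is a function $\tilde S(u,v)$ of $u=\cos\phi$ and $v=\cos\psi$.
The symmetries $k_2\to-k_2$ and $k_1\to k_1+2\pi$ give
\begin{equation}
\tilde S(u,v)=\tilde S(v,u)=\tilde S(-u,-v).
\label{eqn:sym}
\end{equation}
For real $\xi$ and $\zeta$ define
\[
\Theta(\xi,\zeta)
=\frac{\tilde S(\tanh\xi,\tanh\zeta)}{\cosh\xi\,\cosh\zeta}.
\]
Lemma~\ref{lem:spec} for the diagonal mirror shows that
\[
\Theta(\xi,\zeta)=\frac{2}{\cosh\zeta}
\int\frac{\nu(d\omega)}{(1-\omega)e^{\xi}+(1+\omega)e^{-\xi}},
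\]
where $\nu\ne0$ depends on $\zeta$.
In the strip $\Sigma=\{|\im\xi|<\pi/2\}$ the denominator has real part
at least $2e^{-|\re\xi|}\cos(\im\xi)>0$.
So for real $\zeta$ the function $\Theta$ extends holomorphically to
$\xi\in\Sigma$, with positive real part.
By (\ref{eqn:sym}) the same is true with $\xi$ and $\zeta$ exchanged.

We now use the classical cross theorem
(see \cite{JP11} or \cite[Theorem 1.1]{JP08}) in the following case.
{\em A function on the cross $(\Sigma\times\R)\cup(\R\times\Sigma)$
that is holomorphic in each variable when the other is real
extends holomorphically to}
\[
\Omega=\{(\xi,\zeta):|\im\xi|+|\im\zeta|<\pi/2\}.
\]
(The relative extremal function of $\R$ in $\Sigma$ is $2|\im\xi|/\pi$.)
The theorem applies to $\Theta$, and also to $1/(\Theta-\lambda)$
whenever $\re\lambda\le0$.
By the identity theorem the extension of $\Theta$ omits every such $\lambda$.
Thus $\re\Theta>0$ on $\Omega$.

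In the variables $\xi_\pm=\xi\pm\zeta$ the domain $\Omega$ is
$\Sigma\times\Sigma$,
and by (\ref{eqn:sym}) $\Theta$ is even in each of $\xi_+$ and $\xi_-$.
The map $\cosh$ takes $\Sigma$ onto the right half-plane
and identifies only opposite points.
An even holomorphic function on $\Sigma$ is therefore
a holomorphic function of $\cosh$.
It follows that
\[
\Theta=U(\cosh\xi_+,\cosh\xi_-),
\]
where $U$ is holomorphic, with $\re U>0$,
on the product of two right half-planes.

Return to real momenta with $c_1\ne c_2$,
and write $u=\tanh\xi$, $v=\tanh\zeta$.
Then
\[
m:=\frac{c_1+c_2}{2}=uv,
\qquad
r:=\frac{2}{|c_1-c_2|}=\cosh\xi\,\cosh\zeta,
\]
and $\cosh\xi_\pm=(1\pm m)\,r$.
Consequently
\[
S=r\,f(r),\qquad f(r)=U\bigl((1+m)r,\,(1-m)r\bigr).
\]
For fixed $m\in(-1,1)$ the function $f$ maps the right half-plane
holomorphically into itself.
The Schwarz--Pick lemma gives $|f'(r)|\le\re f(r)/\re r$.
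Real momenta correspond to the half-line $r\ge1/(1-|m|)$,
on which $f$ is real.
There $(rf)'=f+rf'\ge0$, which is the assertion.
The case $c_1=c_2$ follows by continuity.
\end{proof}

Let $\langle\cdot\rangle$ be the average over $k\in[-\pi,\pi]^d$, and put
\[
t_i=1-c_i,\qquad E=(t_1+\cdots+t_d)/d .
\]
The probability $R_d$ that simple random walk on $\Z^d$
returns to its starting point is given by $\langle1/E\rangle=1/(1-R_d)$.

\begin{lemma}
\label{lem:ir}
If $G$ is admissible, then $G(e_1)\le R_d\,G(0)$.
\end{lemma}

\begin{proof}
Regard $D=1/S$ as a function of $(t_1,\ldots,t_d)\in[0,2]^d$,
and fix values $t_1,\ldots,t_{d-1}\in(0,2)$.
Consider the path from the origin that raises the first coordinate to $t_1$,
then the second to $t_2$, and so on,
and finally raises the last coordinate from $0$ to $2$.
Parametrize it by the sum $t$ of the coordinates.

By (\ref{eqn:conc}), $D$ is concave in $t$ on each segment.
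At the $i$th corner we display only the coordinates $i$ and $i+1$.
For small $\epsilon>0$, Lemma~\ref{lem:schur} and (\ref{eqn:conc}) give
\[
D(t_i,\epsilon)+D(t_i-\epsilon,0)
\le D(t_i+\epsilon,0)+D(t_i-\epsilon,0)
\le2D(t_i,0).
\]
So the slope does not increase at a corner,
and $D$ is concave along the whole path.
Since $D$ is positive at $t=0$, the ratio $D/t$ is non-increasing.
On the last segment this says that $ES$ is non-decreasing in $t_d$.
By continuity and symmetry,
$ES$ is non-decreasing in every $t_i$ on all of $[0,2]^d$.

The $t_i$ are independent under $\langle\cdot\rangle$,
and the integrable function $1/E$ decreases in each of them.
Harris' inequality \cite{Harris60} therefore yields
\[
G(0)=\langle S\rangle
\le\langle ES\rangle\,\langle1/E\rangle
=\frac{G(0)-G(e_1)}{1-R_d}.
\qedhere
\]
\end{proof}

We need the known values \cite[section 5.9]{Finch03}
\begin{equation}
R_3<0.3406,\quad R_4<0.1933,\quad R_5<0.1352,\quad R_6<0.1048 .
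\label{eqn:R}
\end{equation}
Also $R_{d+1}\le R_d$.
Indeed the mean of $t_1,\ldots,t_{d+1}$ is the average of
the $d+1$ means obtained by leaving out one term,
and $1/E$ is convex in $E$.

\section{Rigorous results}
\label{sec:res}
We show that a paramagnetic state has a low density,
and that a low density forces a low pressure.
For suitable $z$ this contradicts (\ref{eqn:low}).
In the next two lemmas $d\ge3$,
and we assume that the Gibbs state $\mu$ at $(z,b)$ and $h=0$ is unique.

\begin{lemma}
\label{lem:rho}
The density of $\mu$ satisfies
\[
\rho\le\frac{R_d+zb}{1+R_d}.
\]
\end{lemma}

\begin{proof}
The correlations of $\mu$ need not be summable,
so we first switch on the staggered field.
Let $\Cov_h$ be the covariance in $\mu_h$.
By invariance under even translations we can define
\[
G_h(x-y)=\tfrac12\Cov_h(\sigma_x,\sigma_y)
+\tfrac12\Cov_h(\sigma_{x+e_1},\sigma_{y+e_1}).
\]
We claim that $G_h$ is admissible for almost every $h$.
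It is positive definite because it is an average of covariances.

The fields $(\sigma_x)$ and $(\sigma_{x+e_1})$ are both limits of
nearest neighbour systems in cubes centred at $x=0$.
The weights and boundary conditions of these systems are invariant under
permutations and sign changes of the coordinates,
so $G_h$ has these symmetries.
For either mirror, no bond joins $\{\ell>0\}$ to $\{\ell<0\}$.
Given the configuration on the mirror,
the two sides are thus independent and their laws are mirror images.
Let $F$ be a linear combination of the centred variables in $\{\ell\ge0\}$.
The conditional expectation of $F\,\overline{\theta F}$ is then
the squared modulus of the conditional expectation of $F$.
Averaging and passing to the limit gives (\ref{eqn:rp}).

It remains to check summability.
The monotone functions $\mu_h(\sigma_0)$ and $\mu_h(\sigma_{e_1})$
have finite derivatives at almost every $h$.
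For a finite set $\Lambda$ put $W=\sum_{y\in\Lambda}\sigma_y$.
By the FKG inequality, raising the field only in $\Lambda$
has less effect than raising it everywhere:
\[
\frac{\mu_h(\sigma_x\,e^{\epsilon W})}{\mu_h(e^{\epsilon W})}
\le\mu_{h+\epsilon}(\sigma_x)\qquad(\epsilon\ge0).
\]
The two sides agree at $\epsilon=0$, so
$\sum_{y\in\Lambda}\Cov_h(\sigma_x,\sigma_y)\le\partial_h\mu_h(\sigma_x)$.
The terms are non-negative and $\Lambda$ is arbitrary.
This proves the claim.

Lemma~\ref{lem:ir} now gives $G_h(e_1)\le R_d\,G_h(0)$
along a sequence $h\to0$.
Every limit point of $\mu_h$ is a Gibbs state at $h=0$, and hence equals $\mu$.
Since $\sigma_0=n_0$ and $\sigma_{e_1}=1-n_{e_1}$, we obtain
\[
\rho^2-\mu(n_0n_{e_1})\le R_d\,\rho(1-\rho).
\]
A site with an occupied neighbour is occupied with conditional probability
at most $zb$.
Thus $\mu(n_0n_{e_1})\le zb\rho$, and we divide by $\rho$.
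\end{proof}

The second step is an entropy estimate.
Entropy methods for this model go back to Kahn \cite{Kahn01},
and Keevash \cite{Keevash26} also bounds the density from below
by comparing free energies.
Here we keep the loss small in low dimensions
by splitting the neighbours of a site into two halves.

\begin{lemma}
\label{lem:ent}
For every $w>0$,
\begin{equation}
p\le\rho\ln\frac{z(1+w)}{w}
+\sqrt{\frac{\rho(1-\rho)}{z}}\,\ln(1+w)+wb .
\label{eqn:ent}
\end{equation}
\end{lemma}

\begin{proof}
Let $K=\sum_{i=1}^dn_{-e_i}$ and $K'=\sum_{i=1}^dn_{e_i}$.
The sites $-e_i$ precede $0$,
so ${\rm Ent}(\mu)$ is at most the conditional entropy of $n_0$ given $K$.
We bound the latter by Gibbs' inequality,
with the trial law $(wb^K)^{n_0}/(1+wb^K)$:
\[
{\rm Ent}(\mu)\le-\rho\ln w-\mu(n_0K)\ln b
+\mu\bigl(\ln(1+wb^K)\bigr).
\]
This also holds for $b=0$, where $n_0K=0$ almost surely.
Since $\mu(n_0K)=d\,\mu(n_0n_{e_1})$,
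the terms with $\ln b$ cancel in (\ref{eqn:var}).
For $K\ge1$ we have $\ln(1+wb^K)\le wb$.
Therefore
\begin{equation}
p\le\rho\ln(z/w)+\mu(K=0)\ln(1+w)+wb .
\label{eqn:ent2}
\end{equation}

Put $Q=\mu(n_0=K=0)$, so that $\mu(K=0)\le\rho+Q$.
The events $K=0$ and $K'=0$ are both increasing in $\sigma$.
Given $n_0=0$, each of them has probability $Q/(1-\rho)$.
The FKG inequality and then the Gibbs property at the origin give
\[
\frac{Q^2}{1-\rho}
\le\mu(n_0=K=K'=0)
=\frac1z\,\mu(n_0=1,\ K=K'=0)
\le\frac{\rho}{z}.
\]
Inserting this bound on $Q$ in (\ref{eqn:ent2}) proves (\ref{eqn:ent}).
\end{proof}

\begin{theorem}
\label{thm:gas}
Let $z_3=2.2$, $z_4=0.88$, $z_5=0.55$, and $z_d=0.4$ for $d\ge6$.
The lattice gas on $\Z^d$ is ordered whenever
\[
z\ge z_d\qquad\mbox{and}\qquad\max(b,zb)\le e^{-8}.
\]
In particular the hard-sphere lattice gas is ordered for all $z\ge z_d$.
\end{theorem}

\begin{proof}
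Suppose that the Gibbs state is unique.
Take $\bar\rho$ and $w$ from the table below.
Lemma~\ref{lem:rho}, (\ref{eqn:R}) and $e^{-8}<0.00034$ give
$\rho\le\bar\rho<1/2$.
Since $z(1+w)/w>1$,
the right-hand side of (\ref{eqn:ent}) increases with $\rho$ on $[0,1/2]$.
Together with (\ref{eqn:low}) this gives
\begin{equation}
\Delta(z):=I_1-I_2-I_3\le we^{-8},
\label{eqn:Delta}
\end{equation}
where
\[
I_1=\tfrac12\ln(1+z),\quad
I_2=\bar\rho\ln\frac{z(1+w)}{w},\quad
I_3=\sqrt{\frac{\bar\rho(1-\bar\rho)}{z}}\,\ln(1+w).
\]
The values at $z=z_d$ are as follows.
We have rounded $I_1$ down and the last three columns up.
\begin{center}
\begin{tabular}{c|ccc|cccc}
$d$ & $z_d$ & $\bar\rho$ & $w$ & $I_1$ & $I_2$ & $I_3$ & $we^{-8}$\\
\hline
3      & 2.2  & 0.2544 & 0.87 & 0.58157 & 0.39526 & 0.18380 & 0.00030\\
4      & 0.88 & 0.1623 & 0.41 & 0.31563 & 0.17973 & 0.13506 & 0.00014\\
5      & 0.55 & 0.1194 & 0.27 & 0.21912 & 0.11350 & 0.10451 & 0.00010\\
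$\ge6$ & 0.4  & 0.0952 & 0.20 & 0.16823 & 0.08335 & 0.08461 & 0.00007
\end{tabular}
\end{center}
In every row $\Delta(z_d)>we^{-8}$.
For $z\ge z_d$ we have
\[
z\,\Delta'(z)=\frac{z}{2(1+z)}-\bar\rho+\frac{I_3}{2}>0,
\]
because $z_d/(2+2z_d)>\bar\rho$ in every row.
So (\ref{eqn:Delta}) fails for all $z\ge z_d$, a contradiction.
\end{proof}

Since $z_d<1$ for $d\ge4$, we can now prove the main result.

\begin{theorem}
\label{thm:main}
Let $d\ge4$ and $0<H-H_{\rm c}\le|J|/32$.
The antiferromagnetic Ising model on $\Z^d$ is
\begin{enumerate}
\item paramagnetic for $0<\kT<2(H-H_{\rm c})/\ln(2d-1)$,
\item ordered for $16(H-H_{\rm c})\le\kT\le|J|/2$,
\item paramagnetic for $\kT>2d\,|J|$.
\end{enumerate}
Thus it has a re-entrant phase transition for every $d\ge4$.
\end{theorem}

\begin{proof}
In the second range (\ref{eqn:zb}) gives
$0.88<e^{-1/8}\le z<1$ and $b\le e^{-8}$,
so Theorem~\ref{thm:gas} applies.

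For the other two ranges we use Dobrushin's criterion \cite{Dobrushin68a}:
the Gibbs state is unique if changing one neighbour always changes
the conditional occupation probability of a site by less than $1/q$.
With $j$ occupied neighbours this probability is $zb^j/(1+zb^j)$.
The change is at most $z/(1+z)$.
This is less than $1/q$ when $z<1/(q-1)$, which is the first range.
The function $e^t/(1+e^t)$ has slope at most $1/4$,
so the change is also at most $|\ln b|/4=|J|/\kT$.
This is less than $1/q$ in the third range.
\end{proof}

Theorem~\ref{thm:gas} also bounds the direction in which the phase boundary
leaves $(T,H)=(0,H_{\rm c})$.
For each $a\le-\frac12\ln z_d$ the model is ordered on the line
$H=H_{\rm c}+a\kT$ at all sufficiently small $T>0$.
This covers $a\le-0.395$ for $d=3$, $a\le0.063$ for $d=4$,
$a\le0.298$ for $d=5$, and $a\le0.458$ for $d\ge6$.

\section{Summary}
\label{sec:sum}
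We proved that the antiferromagnetic Ising model on $\Z^d$
has a re-entrant phase transition for every $d\ge4$
and every field with $H_{\rm c}<H\le H_{\rm c}+|J|/32$.
The absence of re-entrance that Yamagata found on the simple cubic lattice
therefore extends to no hypercubic lattice of higher dimension.

For the hard-sphere lattice gas we proved order at
$z\ge2.2$, $0.88$, $0.55$ and $0.4$ in $d=3,4,5$ and $6$.
Together with the uniqueness results of \cite{SSSY17},
this confines every transition between uniqueness and order to
\[
0.822\le z\le2.2\quad(d=3),
\qquad
0.508\le z\le0.88\quad(d=4).
\]
The case $z=1$ shows that uniformly weighted independent sets of $\Z^d$
have long-range order for all $d\ge4$.

Our interval for $d=3$ contains $z=1$.
The absence of re-entrance on the simple cubic lattice,
and with it the optimality of the condition $d\ge4$,
thus still rests on simulations.
We have not shown that there are only two transitions as $T$ varies,
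and we have not treated the body-centred cubic lattice.

\end{document}
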